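\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{Def}{Definition}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Theo}{Theorem}
\newcommand{\Proof}{\par\smallskip\noindent\upshape\textbf{Proof} }
\newcommand{\la}{\leftarrow}
\newcommand{\ra}{\rightarrow}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\tr}[1]{\langle #1\rangle}
\newcommand{\I}[1]{[\![#1]\!]}
\newcommand{\nf}[1]{#1{\downarrow}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\SN}{\mathrm{SN}}
\newcommand{\Pow}{\mathrm{Pow}}
\newcommand{\mem}{\mathrel{\varepsilon}}

\begin{document}
\begin{center}
{\Large\bf A Complete Proof Synthesis Method\\[3pt]
for All Normalizing Pure Type Systems}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

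\section*{Abstract}

We give a sound and complete proof synthesis method for every normalizing pure
type system extended with $\eta$-conversion, functional or not. For a finite
system the search tree is finitely branching and contains each proof exactly
once up to $\beta\eta$-conversion. The only hypothesis is weak
$\beta$-normalization of the system without $\eta$. We show that this
hypothesis implies strong normalization of the system with $\eta$, which proves
a conjecture of Geuvers. We also show that it is necessary, and that it is
decidable for finite systems.

\section*{Introduction}

In a type system, searching for the proofs of a proposition means enumerating
the terms of a type. Dowek \cite{Dowek} gave a method for the eight systems of
Barendregt's cube with $\eta$-conversion, and proved that it finds every proof
up to conversion. His argument assumes the $\beta\eta$-normalization of an
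auxiliary system. For this he refers to a conjecture of Geuvers
\cite{Geuvers92}: a strongly normalizing pure type system remains so when
$\eta$ is added. He also suggests that the method should extend to every
normalizing pure type system.

In this paper we prove the conjecture and obtain the extension. We define
\emph{paradoxical} systems by a condition on a graph built from the axioms and
the rules. A paradoxical system has a proof with no normal form, already
without $\eta$. Every other system is strongly normalizing, even with $\eta$
(Theorem~\ref{norm}). This also settles the $\beta\eta$ case of the
Barendregt--Geuvers--Klop conjecture \cite[Conjecture 8.1.2]{Geuvers93}, and
shows that normalization of a finite pure type system is decidable.

We first prove this dichotomy. Then we describe the method and show that it is
sound and complete for every system that is not paradoxical
(Theorems~\ref{sound} and~\ref{complete}). All arguments take place in ZFC.

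\section{Outline of the Method}

\subsection{Enumerating Normal Terms}

As in \cite{Dowek}, we build a normal $\eta$-long term from its root. We choose
a head symbol, put existential variables in place of the arguments, and keep
the typing conditions as equations. Mu\~noz \cite{Munoz} recast this idea with
explicit substitutions, and Norman and Avigad \cite{NA25,NA26} implemented it.
Lengrand, Dyckhoff and McKinna \cite{LDM} gave a proof search framework for all
pure type systems with $\beta$-conversion.

With polymorphism, the number of arguments of a head variable is not known in
advance. The method of \cite{Dowek} tries every number, which gives infinite
branching. We use variables for lists of arguments, as in \cite{LDM}, and
extend a list only when the type shows that an argument is needed.

\subsection{Normalization and $\eta$-conversion}

Such a search is complete only if proofs have normal forms. Adding $\eta$ to
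the conversion rule makes more terms typable, so normalization without $\eta$
does not directly give normalization with it. Confluence and normal forms in
systems with $\eta$ are studied in \cite{Geuvers92,Geuvers93,Barthe}.

The closest earlier result is due to OpenAI \cite{OpenAI}: a weakly
$\beta$-normalizing pure type system is strongly $\beta$-normalizing. (A
non-dependent case was proved in \cite{BHS}.) The general plan of our Sections 3
to 5 is that of \cite{OpenAI}. In particular, the following ideas appear there:
\begin{itemize}
\item sort profiles, their signed graph, and induction on its components;
\item candidates closed under head expansion, in a saturated context;
\item a separate treatment of the simple components, and value spaces built by
well-founded recursion or by finite stages for the others;
\item the exclusion of a configuration of the graph by a paradox in the style
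of Girard and Hurkens \cite{Girard,Hurkens}.
\end{itemize}
That work assumes weak normalization and does not treat $\eta$. We use none of
its results.

\subsection{Types Not Yet Known to Normalize}

We have to build a model with no normalization hypothesis. The difficulty is
that the range of a quantifier may be computed by a proof, whose normalization
is the very thing to be shown. A function can therefore be evaluated only on
arguments taken in a reducibility candidate. Extending it by a default value
would violate $\eta$. Restricting it to the candidate makes the function space
depend on the candidate, which cannot be recovered from a type computed by a
proof.

Our solution is to make the \emph{cardinality} of the function space independent
of the candidate. Every candidate contains the variables, and we give sizes to
types in such a way that variables already produce the largest instances of a
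codomain (Proposition~\ref{dominate}). Abstraction and application are then
interpreted through bijections, which respect $\eta$.

\section{Pure Type Systems and Their Graphs}

\subsection{Definition}

A \emph{pure type system} $\T$ consists of a set $S$ of sorts, a set
$Ax\subseteq S^2$ and a set $R\subseteq S^3$. It is \emph{finite} if $S$ is.
We do not assume that $Ax$ or $R$ is functional. Terms are given by
$$t ::= s \mid x \mid (t~t) \mid [x:t]t \mid (x:t)t,$$
the last two forms being abstraction and product. We write $A\ra B$ for a
non-dependent product.

\begin{Def} Typing Rules

\upshape The empty context is well-formed, and so is $\Gamma[x:A]$ if
$\Gamma\vdash A:s$. In a well-formed context, $s:s'$ for $\tr{s,s'}\in Ax$, and
each variable has its declared type. The other rules are
$$\frac{\Gamma\vdash A:s\quad\Gamma[x:A]\vdash B:s'\quad\tr{s,s',s''}\in R}
{\Gamma\vdash(x:A)B:s''}\qquad
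\frac{\Gamma\vdash(x:A)B:s\quad\Gamma[x:A]\vdash t:B}
{\Gamma\vdash[x:A]t:(x:A)B}$$
$$\frac{\Gamma\vdash t:(x:A)B\quad\Gamma\vdash u:A}{\Gamma\vdash(t~u):B[x\la u]}
\qquad
\frac{\Gamma\vdash t:A\quad\Gamma\vdash B:s\quad A\text{ converts to }B}
{\Gamma\vdash t:B}$$
We get the system $\T_\beta$ with $\beta$-conversion and the system
$\T_{\beta\eta}$ with $\beta\eta$-conversion.
\end{Def}

Both systems satisfy weakening, substitution, generation (inversion of the
rules) and subject reduction for $\beta$ \cite{Bar92,Geuvers93}. A \emph{type}
is a term that has a sort. If $p$ is a non-empty set of sorts, a
\emph{$p$-type} is a term that has every sort of $p$. A term is \emph{neutral}
if it is a variable, its \emph{head}, applied to zero or more arguments.

\begin{Def} Erasure

\upshape The \emph{erasure} $|t|$ is the \emph{pure} term obtained by replacing
each $[x:A]u$ by $\lambda x.u$. We write $t\equiv u$ when $|t|$ and $|u|$ are
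$\beta\eta$-convertible.
\end{Def}

The relation $\equiv$ is the usual $\beta\eta$-conversion, since
$[x:B](([x:A]t)~x)$ reduces to both $[x:A]t$ and $[x:B]t$. On pure terms,
$\beta\eta$-reduction is confluent. A pure term has a $\beta\eta$-normal form if
and only if it has a $\beta$-normal form, and leftmost reduction finds the
latter \cite{Bar84}. (To apply these results, code $(x:A)B$ as
$(c~A~\lambda x.(c~B))$ with $c$ a constant.) So a sort, a product and a neutral
term are never convertible to one another. Convertible products have
convertible domains and codomains. Convertible neutral terms have the same head
and convertible arguments.

\subsection{The Graph of a System}

Let $\T$ be finite. We put $Ax(s)=\{s'\mid\tr{s,s'}\in Ax\}$ and
$$R(p,q)=\{s''\mid\tr{s,s',s''}\in R\text{ for some }s\in p,\ s'\in q\}.$$

\begin{Def} The Graph $G$

\upshape The \emph{vertices} form the least family of non-empty sets of sorts
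that contains $\{s\}$ and $Ax(s)$ whenever $Ax(s)\neq\emptyset$, and contains
the non-empty subsets of $p$ and of $R(p,q)$ whenever it contains $p$ and $q$.

A \emph{triple} consists of vertices $\tr{p,q,r}$ with $r\subseteq R(p,q)$. It
gives a \emph{negative} edge from $p$ to $r$ and a \emph{positive} edge from $q$
to $r$. There is also a positive \emph{inclusion} edge from $p$ to each vertex
$p'\subseteq p$. A path, possibly empty, is \emph{even} or \emph{odd} according
to its number of negative edges. A \emph{component} is a strongly connected
component.

For a set $X$ of vertices, $S_X$ is the set of sorts $s$ with $\{s\}\in X$ and
$Ax(s)\neq\emptyset$. The set $K(X)$ consists of the vertices reachable by
positive edges from some $Ax(s)$ with $s\in S_X$.
\end{Def}

If the types in a component $C$ are read as propositions, then $K(C)$ contains
the types of predicates.

\begin{Def} The Graph $G_C$

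\upshape Let $C$ be a component of $G$. The graph $G_C$ has vertex set $K(C)$.
It has the positive edges of $G$ between these vertices, and the negative edges
of the triples $\tr{p,q,r}$ with $p,q\in K(C)$.

A vertex $p\in K(C)$ is a \emph{quantifier vertex} if there is a triple
$\tr{p,q,r}$ with $q,r\in C$. A vertex that has paths in $G_C$ to quantifier
vertices is \emph{even} if all these paths are even, \emph{odd} if all are odd,
and \emph{mixed} otherwise.
\end{Def}

\begin{Def} Paradoxical System

\upshape A component $C$ of $G$ is \emph{rich} if it contains an odd closed
path and the three vertices of some triple. A component $E$ of $G_C$ is
\emph{impredicative} if there is a triple $\tr{p,q,r}$ with $p\in K(E)$ and
$q,r\in E$.

A finite system is \emph{paradoxical} if, for some rich $C$, the graph $G_C$ has
an impredicative component that contains a negative edge and whose vertices are
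mixed. An infinite system is paradoxical if one of its finite subsystems is.
\end{Def}

For finite systems this condition is decidable. For functional ones all
vertices are singletons, so it is decidable in polynomial time.

\subsection{Examples}

We identify a singleton with its element. In the system $U^-$ we have
$*:\Box:\triangle$ and the rules $\tr{*,*,*}$, $\tr{\Box,*,*}$,
$\tr{\Box,\Box,\Box}$, $\tr{\triangle,\Box,\Box}$. It is paradoxical, with
$C=\{*\}$ and $E=\{\Box\}$.

The system $Meta$ of \cite{Dowek} adds to the Calculus of Constructions the
axiom $Type:Extern$ and the rules $\tr{s,Extern,Extern}$ for $s=Prop,Type$. Its
only rich component is $\{Prop,Type\}$ and the only mixed vertex is $Type$. We
have $K(\{Type\})=\{Extern\}$, and no rule begins with $Extern$. So $Meta$ is not
paradoxical. Neither is the system of \cite{SK}, despite its axiom $s:s$, since
no closed path in it has a negative edge.

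Parity matters. Take the axioms $*:o$ and $a:\triangle$ and the rules
$\tr{*,*,*}$, $\tr{a,o,b}$, $\tr{b,o,a}$, $\tr{\triangle,a,a}$, $\tr{a,*,*}$.
The only rich component is $C=\{*\}$. In $G_C$, the component $\{a,b\}$ is
impredicative and has negative edges, but $a$ is even and $b$ is odd. The system
is not paradoxical. It becomes so when $\tr{b,*,*}$ is added.

\section{Paradoxical Systems}

In this section $\T$ is finite and paradoxical, with components $C$ and $E$. We
work in $\T_\beta$ extended, for each vertex $p$, with two constants $\top_p$
and $\bot_p$ that have all the sorts of $p$. Such constants are allowed in the
definition of \cite{Bar92}. A judgement in an infinite context means a judgement
in a finite well-formed part of it.

\subsection{A Context with No Normal Refutation}

A \emph{simple type} is a type built from the new constants with $\ra$. We read
it as a formula of classical propositional logic. The context $\Gamma_0$ declares
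a variable of each simple type that is a tautology.

A vertex $q$ is an \emph{answer} if there is a triple $\tr{p,q,r}$ with
$p,r\in C$. An extension of $\Gamma_0$ is \emph{inconsistent} if $\bot_q$ is
inhabited in it for some answer $q$.

\begin{Prop}\label{answers}
In an inconsistent context, $\bot_q$ is inhabited for every answer $q$.

\Proof An inhabitant $e$ of a false simple type $F$ can be carried along any edge
of $G$. Along the positive edge of $\tr{p,q,r}$, take $[x:\top_p]e$. Along its
negative edge, take $[x:\top_p](g~e)$, where $g:F\ra\bot_q$ is in $\Gamma_0$.
Each of these terms inhabits a false simple $r$-type. Along an inclusion edge,
keep $e$.

Now let $\tr{p,q,r}$ be a triple with $p,r\in C$. Every answer has a path to
$p$, so some false simple $p$-type $F$ is inhabited. Apply the variable of type
$F\ra\bot_q$.
\end{Prop}

\begin{Prop}\label{nonormal}
If $\Gamma_0\vdash t:\bot_q$, then $|t|$ has no normal form.

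\Proof Otherwise, lifting the $\beta$-reductions, we may assume that $|t|$ is
$\beta$-normal. Consider a term with $\beta$-normal erasure whose type and
hypotheses are simple, up to conversion. It is an abstraction or a neutral term,
and its body or its arguments satisfy the same assumptions. By induction, its
type is a classical consequence of its hypotheses. But $\bot_q$ does not follow
from tautologies.
\end{Prop}

It remains to show that $\Gamma_0$ is inconsistent. We assume that it is
consistent and derive a contradiction.

\subsection{Formulas}

Enumerate the finite lists of declarations, each infinitely often. Starting from
$\Gamma_0$, append a copy of the current list, with fresh variables, whenever the
result is well-formed and consistent. The union $\Gamma_\infty$ is consistent,
and every finite list that is consistent with it has a copy in it. A term is
\emph{closed} if it is typed in $\Gamma_\infty$. A closed type is \emph{true} if
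it is inhabited in $\Gamma_\infty$.

Fix a vertex $c_0\in C$ and call the $c_0$-types \emph{formulas}. All the
constructions below are syntactic: they make sense in every extension of
$\Gamma_0$ and commute with substitution. Claims about truth concern their closed
instances.

\begin{Prop}\label{logic}
There are operations $\neg\varphi$, $\varphi\Rightarrow\psi$ and
$\forall x:A.\,\psi$ on formulas that obey the classical truth conditions. Here
$A$ is a $p$-type for a quantifier vertex $p$, and $x$ ranges over the closed
terms of type $A$. For $s\in S_C$, there are truth-preserving translations from
formulas to terms of type $s$ and back.

\Proof For a path $\pi$ in $C$, define $\pi[B]$ edge by edge. The positive edge
of $\tr{p,q,r}$ sends $B$ to $\top_p\ra B$, its negative edge sends $B$ to
$B\ra\bot_q$, and an inclusion edge does nothing.

Positive edges preserve truth. Negative edges reverse it. Indeed, $B$ and
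$B\ra\bot_q$ are not both true. If $B$ is not true, then $\Gamma_\infty[y:B]$ is
inconsistent, so $B\ra\bot_q$ is true by Proposition~\ref{answers}. Since $C$ has
an odd closed path, any two of its vertices are joined by paths of both
parities. This gives negation and the translations.

Let $\tr{p,q,r}$ be a triple with $q,r\in C$ and let $A$ be a $p$-type. Choose an
even path $\pi$ from $c_0$ to $q$ with at least one negative edge. Then
$\pi[\psi]$ has the form $\top\ra\dots\ra\top\ra B\ra\bot_{q'}$ for an answer
$q'$. If the $r$-type $(x:A)\pi[\psi]$ is true, so is every closed instance of
$\psi$. If it is not true, then $\Gamma_\infty[x:A][y:B]$ is consistent, and a
copy of these two declarations gives a false instance of $\psi$.

Carrying this product to $c_0$ along an even path gives the quantifier. For
implication, use a triple inside $C$, and let $A$ be $\varphi$ carried to $p$
along an even path.
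\end{Prop}

We now use all the classical connectives and reason about truth classically.

\subsection{Predicates}

\begin{Def} Coding

\upshape A type $T$ \emph{codes} a type $A$ if we are given a formula $a\in t$,
for $a:A$ and $t:T$, and a term $\{a\mid\varphi\}:T$ for every formula $\varphi$,
such that $b\in\{a\mid\varphi\}$ is true exactly when $\varphi[a\la b]$ is.
\end{Def}

For $q\in K(C)$, a positive path from $Ax(s)$ to $q$, with $s\in S_C$, gives a
$q$-type $\Omega_q=\top\ra\dots\ra\top\ra s$. By Proposition~\ref{logic}, a
formula can be turned into a term of type $\Omega_q$ and recovered with the same
truth value. For a path $\pi$ in $G_C$, define $\pi\tr{A}$ like $\pi[A]$, but
with $\Omega_q$ in place of $\bot_q$.

\begin{Prop}\label{oddcode}
If $\pi$ is odd, then $\pi\tr{A}$ codes $A$.

\Proof With one negative edge, membership is application and comprehension is
abstraction. The prefixes $\top_p\ra$ are introduced by a dummy abstraction and
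removed by application to the variable of type $\top_p$. If $T_1$ codes $A$,
$T_2$ codes $T_1$ and $T_3$ codes $T_2$, then $T_3$ codes $A$: define $a\in t_3$
as $\{t_1\mid a\in t_1\}\in t_3$, and represent $\varphi$ by
$\{t_2\mid\{a\mid\varphi\}\in t_2\}$. We conclude by induction on the number of
negative edges.
\end{Prop}

For each vertex $p\in E$, fix an odd path to a quantifier vertex. It gives, for
each $p$-type $A$, a type $\Pow(A)$ that codes $A$ and over which we can quantify.
Define $a=b$ as $\forall H:\Pow(A).\,a\in H\Rightarrow b\in H$. This formula is
true exactly when $a$ and $b$ satisfy the same formulas.

\begin{Prop}\label{code}
If $\pi$ lies in $E$ and has a negative edge, then $\pi\tr{A}$ codes $A$.

\Proof By induction it suffices to compose two codings. Let $T$ code $A$ and let
$T'$ code $T$. For $H:\Pow(A)$, put $\iota H=\{a\mid a\in H\}:T$. Define
$a\in t'$ as $\exists H.\ \iota H\in t'\wedge a\in\iota H$, and represent
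$\varphi$ by $\{t:T\mid t=\iota\{a\mid\varphi\}\}$.
\end{Prop}

\subsection{The Diagonal Argument}

Let $\tr{p,q,r}$ be a triple that makes $E$ impredicative. There is a $p$-type
$L=\top\ra\dots\ra\top\ra d$ with $d\in S_E$. A term $\xi:L$, applied to
variables of the types $\top$, gives a term $X_\xi:d$.

Choose paths $\pi_0$ from $\{d\}$ to itself, $\pi_1$ from $\{d\}$ to $q$, and
$\pi_2$ from $r$ to $\{d\}$, each lying in $E$ and containing a negative edge.
For $X:d$, put $X'=\pi_0\tr{X}$. For $H:\Pow(X)$, put
$\iota H=\{a\mid a\in H\}:X'$.

A \emph{set} over $X$ is a term $P:\Pow(X')$, and a \emph{family} over $X$ is a
term $c:\Pow(X'')$. Define
\begin{align*}
P\subseteq Q&\quad\text{as}\quad
  \forall H:\Pow(X).\ \iota H\in P\Rightarrow\iota H\in Q,\\
P\subset Q&\quad\text{as}\quad P\subseteq Q\wedge\neg\,Q\subseteq P,\\
P\mem c&\quad\text{as}\quad\iota P\in c,\\
b\sqsubseteq c&\quad\text{as}\quad\forall P.\ P\mem b\Rightarrow P\mem c,\\
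b\prec c&\quad\text{as}\quad b\sqsubseteq c\ \wedge\
  \exists Q.\,(Q\mem c\wedge\forall P.\ P\mem b\Rightarrow P\subset Q).
\end{align*}
The relation $\prec$ is transitive. If $\iota c=\iota c_1$, then $c$ and $c_1$
have the same members, hence the same predecessors. Call two sets
\emph{equivalent} if each is included in the other. If $\varphi(P)$ respects
equivalence, then the family $\{h\mid\exists P.\ h=\iota P\wedge\varphi(P)\}$ has
as members exactly the sets that satisfy $\varphi$.

A family $c$ is \emph{accessible} if $\iota c\in H$ for every $H:\Pow(X''')$ such
that
$$\forall c_1.\ (\forall b\prec c_1.\ \iota b\in H)\Rightarrow\iota c_1\in H.$$
Taking $H=\{h\mid\forall c.\ h=\iota c\Rightarrow\varphi(c)\}$ justifies
induction along $\prec$ on accessible families, for any formula $\varphi$. It
follows that a family is accessible if and only if all its predecessors are.

Now put
$$U=(\xi:L)\,\pi_1\tr{X_\xi'''},\qquad V=\pi_2\tr{U},\qquad
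\theta_\xi c=\{u:U\mid\iota c\in(u~\xi)\}:V,$$
where $c$ is a family over $X_\xi$. We have $V:d$, so dummy abstractions give a
term $\xi_0:L$ with $X_{\xi_0}=_\beta V$. Write $\theta$ for $\theta_{\xi_0}$.
For a closed family $c$ over $V$, consider the following collections of closed
terms, taken modulo the formula $=$:
$$Y_c=\{\theta b: b\prec c\},\qquad Z_c=Y_c\cup\{\theta c\}.$$

\begin{Prop}\label{theta}
If $\theta c=\theta c_1$, then $Y_c=Y_{c_1}$.

\Proof For $v:V$, let $u_v:U$ be the term
$$[\xi:L]\{h:X_\xi'''\mid\exists b\,\exists c_2.\
h=\iota c_2\wedge b\prec c_2\wedge\theta_\xi b=v\}.$$
Then $u_v\in\theta c$ is equivalent to $\iota c\in(u_v~\xi_0)$, and this holds
exactly when $v$ belongs to $Y_c$.
\end{Prop}

\begin{Prop}\label{incons}
The context $\Gamma_0$ is inconsistent.

\Proof We continue under the contrary assumption. Let $c$ be an accessible family
over $V$. Then $\theta c\notin Y_c$, by induction: if $\theta c=\theta b$ with
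$b\prec c$, Proposition~\ref{theta} gives $\theta b\in Y_b$. So $b\prec c$
implies $Z_b\subsetneq Z_c$.

Conversely, let $Z_{c_1}\subsetneq Z_c$. Then $\theta c_1\in Z_c$, and
$\theta c_1\neq\theta c$ by Proposition~\ref{theta}. So $\theta c_1=\theta b$,
and hence $Z_{c_1}=Z_b$, for some $b\prec c$.

Define the set
$Q_c=\{g:V'\mid\theta c\in g\vee\exists b\prec c.\ \theta b\in g\}$. The formula
$\iota H\in Q_c$ says that $H$ meets $Z_c$. Taking singletons for $H$, we see
that $Q_b\subseteq Q_c$ if and only if $Z_b\subseteq Z_c$. Let $w$ be the family
of the sets equivalent to some $Q_c$ with $c$ accessible. Let $w_c$ be the family
of the sets $P\mem w$ with $P\subset Q_c$.

By induction on an accessible $c$, every $b\sqsubseteq w_c$ is accessible.
Indeed, each member of $b$ is equivalent to some $Q_{c_1}$ with $c_1\prec c$. So
each $b_1\prec b$ satisfies $b_1\sqsubseteq w_{c_1}$ for such a $c_1$. Every
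predecessor $b$ of $w$ satisfies $b\sqsubseteq w_c$ for some accessible $c$, so
$w$ is accessible. Hence $Q_w\mem w$ and $w_w\prec w$.

However, no accessible $c$ satisfies $w_c\prec c$, again by induction. If
$b=w_c\prec c$, then $b$ is accessible and $Q_b\subset Q_c$. So $Q_b\mem b$ and
$w_b\sqsubseteq b$, which gives $w_b\prec b$. We have reached a contradiction.
\end{Prop}

\begin{Lem}\label{paradox}
If $\T$ is paradoxical, there is a judgement $\Gamma\vdash t:P$ of $\T_\beta$,
with $P$ a type, such that $|t|$ has no normal form.

\Proof We may assume that $\T$ is finite. Propositions~\ref{nonormal}
and~\ref{incons} give such a judgement with the new constants. By induction on
the definition of vertices, there is for each vertex $p$ a $p$-type of $\T_\beta$
built with arrows from sorts and variables. Declare these variables first, and
replace $\top_p$ and $\bot_p$ by that type. The replacement preserves typing.
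The inserted terms are normal and are not abstractions, so it neither creates nor
removes a $\beta$-redex in any reduct.
\end{Lem}

\section{Marked Terms}

In this section $\T$ is finite. We record types inside terms, as in
\cite{DHW,MW}, so that normalization of a term gives normalization of the types
of its subterms. We abbreviate ``strongly normalizing'' to SN.

\begin{Def} Marked Terms

\upshape Marked terms are given by
$$M::=s\mid x\mid(x:M)M\mid\lambda_Tx.M\mid M\cdot_TM,$$
where the \emph{mark} $T$ is a marked product and counts as a subterm. The
reduction $(\lambda_Tx.M)\cdot_{T'}N\ra M[x\la N]$ is allowed everywhere. Erasure
deletes the marks, and $\equiv$ is defined as before. A \emph{class} is a class
for $\equiv$.

Sorts, variables and products are typed by the usual rules, with no condition on
the context. If $T=(x:A)B$ has a sort, then $\lambda_Tx.M:T$ when $M:B$ under
$x:A$, and $M\cdot_TN:B[x\la N]$ when $M:T$ and $N:A$. If $M:A$ and $A\equiv B$,
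then $M:B$.
\end{Def}

Weakening, substitution and subject reduction follow by induction on
derivations, the last using the injectivity of products. Reduction is
orthogonal, hence confluent, and we write $\nf M$ for the normal form.

A sort or a product cannot be applied. So a well-typed application is either
neutral or has a head redex. In the second case it is SN as soon as its head
reduct, and the argument and marks of that redex, are SN. On SN terms, the union
of reduction and of the strict subterm relation is well-founded. \emph{Induction
on an SN term} refers to this relation.

Convertible neutral terms have convertible types, by induction on the number of
arguments. So two convertible normal terms of the same type fall in one of two
cases.
\begin{itemize}
\item They have the same constructor and pairwise convertible immediate subterms.
\item One is $\lambda_Ty.P$, the other is a neutral term $M$, and
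$P\equiv M\cdot_Ty$.
\end{itemize}
If an abstraction node has size 3 and the other nodes have size 1, the new pairs
have a smaller total size. We call this \emph{induction by comparison}, and write
$\#M$ for the size of $M$.

\begin{Prop}\label{profile}
If $T$ is a normal marked type, $T':s$ and $T\equiv T'$, then $T:s$.

\Proof By induction on $T$. The term $|T'|$ has a $\beta$-normal form, so by
subject reduction we may assume that it is $\beta$-normal. Then $T$ and $T'$ are
the same sort, or are both neutral, or are both products. Convertible neutral
terms have the same types. For products, apply the induction hypothesis to the
domain and the codomain, and use the rule that types $T'$.
\end{Prop}

\begin{Def} Proper Type, Profile

\upshape A term or a class $A$ is \emph{proper} if it is convertible to a normal
marked type $T$. Its \emph{profile} $\pr(A)$ is the set of sorts of $T$, which
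does not depend on the choice of $T$. A context is \emph{proper} if each declared
type is proper in the part before it. An \emph{instance} of $A$ is its image
under a well-typed substitution.
\end{Def}

From now on contexts are proper.

\begin{Prop}\label{edges}
Profiles are vertices. If $T=(x:A)B$ is proper, then $\tr{\pr(A),\pr(B),\pr(T)}$
is a triple. If $A'$ is a proper instance of a proper $A$, then
$\pr(A')\supseteq\pr(A)$, so there is a positive edge from $\pr(A')$ to $\pr(A)$.

\Proof A sort $s$ has profile $Ax(s)$ and a product has profile
$R(\pr(A),\pr(B))$. A neutral type has a single sort $s$. The type of a neutral
term is convertible to a term that has a sort. Here that term reduces to $s$, so
$Ax(s)\neq\emptyset$. The last claim follows from substitution and
Proposition~\ref{profile}.
\end{Prop}

By enumeration we build an infinite proper context $\Delta$, in which each
variable $v$ has a \emph{label} $n(v)\in\mathbb N$. We arrange that for each
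proper type of $\Delta$ and each label, there are infinitely many variables with
that type and label. Every finite proper context embeds in $\Delta$ by renaming.

\section{Normalization}

Until Theorem~\ref{norm}, $\T$ is finite and not paradoxical, and terms are
marked and well-typed. We prove the following for each component $C$ of $G$.
\begin{quote}
$(H_C)$\quad If $M$, $N$ and $T$ are SN in $\Delta$ and $\pr(T)\in C$, then
$M\cdot_TN$ is SN.
\end{quote}
We fix $C$ and assume the statement for all the other components that have a path
to $C$. A proper type is \emph{low} if its profile has a path to $C$. Domains,
codomains and proper instances of low types are low.

\subsection{Candidates}

\begin{Def} Candidate

\upshape Let $\SN(A)$ be the set of SN terms of type $A$ in $\Delta$. A
\emph{candidate} is a subset of $\SN(A)$ that contains all its neutral elements,
and that contains an element of $\SN(A)$ whenever it contains its head reduct.
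\end{Def}

\begin{Def} Environment

\upshape An \emph{environment} $\rho$ for a finite context $\Gamma$ is a
well-typed substitution from $\Gamma$ to $\Delta$, taken up to $\equiv$, together
with \emph{values} for some of the variables. The other variables are
\emph{inert}. We write $(\rho,u,a)$ for the extension that gives a new variable
the class of $u$ and the value $a$.

A normal type $T$ is \emph{active} under $\rho$ if $T\rho$ is proper and both
$\pr(T)$ and $\pr(T\rho)$ are in $C$. For a low $T$, this depends only on $T\rho$.
\end{Def}

The permitted values, the value $\val(M,\rho)$ of a term and the \emph{validity}
of a term are defined in Section~\ref{poor} if $C$ is not rich, and in
Section~\ref{values} if it is.

\begin{Def}\label{interp} Interpretation of a Normal Type

\upshape
\begin{itemize}
\item If $T$ is a sort or is not active, then $\I T\rho=\SN(T\rho)$, and $T$ is
valid.
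\item If $T$ is active and neutral, then $\I T\rho$ is the least candidate that
contains $\val(T,\rho)\cap\SN(T\rho)$. The type $T$ is valid if it is valid as a
term.
\item Let $T=(x:A)B$ be active. Consider the terms $u\in\I A\rho$, and the
extensions $\rho'$ of $\rho$ by $u$ in which $x$ has an arbitrary value if
$\pr(B)\in C$ and is inert otherwise. Then $\I T\rho$ is the set of
$t\in\SN(T\rho)$ such that $t\cdot_{T'}u\in\I B\rho'$ for all these $u,\rho'$ and
all SN marks $T'$ that make the application well-typed. The type $T$ is valid if
$A$ is valid under $\rho$ and $B$ is valid under all these $\rho'$.
\end{itemize}
\end{Def}

By induction on $T$, using the remark on head redexes in Section 4, $\I T\rho$ is
a candidate.

\subsection{Components That Are Not Rich}\label{poor}

In this case a value is a subset of $S_C$. For an active neutral type $T$, the
set $\val(T,\rho)$ contains all terms if the head of $T$ has a value containing
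the sort of $T$, and is empty otherwise. Every term is valid. By induction,
convertible normal types have the same interpretation.

\begin{Prop}\label{poorinst}
Let $B$ be a normal type in $\Gamma[x:A]$ with $\pr(B)\in C$. Let
$\Gamma\vdash N:A$ and let $U\equiv B[x\la N]$ be a normal type. There is a value
$a$ such that $\I B(\rho,N\rho,a)\subseteq\I U\rho$.

\Proof Descend from $B$ through domains and codomains whose profiles are in $C$.
Each position reached gives a path in $C$ to $\pr(B)$. Call the position even or
odd like this path. Two neutral types of the same sort reached in this way have
the same parity. This is clear if $C$ has no odd closed path. Otherwise $C$
contains no triple, and at most one neutral type is reached. Let $a$ be the set of
sorts of the neutral types with head $x$ in odd positions.

Let $B_0$ be at one of these positions, and let $U_0\equiv B_0[x\la N]$ be at the
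same position in $U$. Extend the two environments in the same way. We show by
induction that $\I{B_0}\subseteq\I{U_0}$ at even positions, and the converse at
odd ones.

The two types are low and have the same instance, so both are active or neither
is. Inactive types, sorts, and neutral types with a head other than $x$ give
equality. A neutral type with head $x$ is interpreted by the least candidate at
an even position and by the greatest at an odd one. The interpretation of a
product decreases with its domain and increases with its codomain. If the bound
variable has a value on one side only, both codomains are inactive and the value
plays no role.
\end{Prop}

\subsection{Kinds and Levels}

In Sections 5.3 to 5.5, $C$ is rich.

\begin{Def} Kind, Tame Type

\upshape Let $X$ be a set of vertices. A proper type is an \emph{$X$-kind} if it
is convertible to a normal type $(x_1:A_1)\dots(x_k:A_k)L$, where $L$ is a sort of
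$S_X$ or is neutral with $\pr(L)\in K(X)$. A \emph{kind} is a $C$-kind. A type is
\emph{tame} if it is low and, in case it is a kind, its profile is even, odd or
mixed.
\end{Def}

Proposition~\ref{edges} gives the following facts.
\begin{itemize}
\item The profile of an $X$-kind is in $K(X)$. A proper product is an $X$-kind
exactly when its codomain is. A proper type that has an $X$-kind as an instance is
an $X$-kind.
\item If a product is a kind, the edge from its codomain is in $G_C$. So is the
edge from its domain, when the domain is a kind.
\item Codomains and proper instances of tame types are tame. The domain of a tame
kind is tame.
\item If $(x:A)B$ and $B$ have profiles in $C$, then $A$ is tame. If moreover $A$
is a kind, then $\pr(A)$ is a quantifier vertex.
\end{itemize}

A vertex with a path in $G_C$ to a mixed vertex is mixed. Number the mixed
components of $G_C$ as $E_1,\dots,E_\ell$, so that a path from $E_i$ to $E_j$
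implies $i\le j$. Since $\T$ is not paradoxical, an impredicative $E_j$ has no
negative edge.

The next definition collects the variables that can influence the shape of a type
of such a component $E$.

\begin{Def} Visible Variables

\upshape For a normal term $M$, we define a set $W(M)=W_E(M)$.
\begin{itemize}
\item $W(s)=\emptyset$ and $W(\lambda_Tx.P)=W(P)\setminus\{x\}$.
\item $W((x:A)B)=W(A)\cup(W(B)\setminus\{x\})$ if this product is a kind. Otherwise
it is empty.
\item If $M$ is neutral and its type is not an $E$-kind, then $W(M)=\emptyset$.
\item For the other neutral terms, $W(x)=\{x\}$, and $W(M_1\cdot_{(y:A)B}M_2)$ is
$W(M_1)\cup W(M_2)$ if $A$ is an $E$-kind and $W(M_1)$ otherwise.
\end{itemize}
\end{Def}

The types of the variables of $W(M)$ are $E$-kinds. By induction by comparison,
convertible normal terms of the same type have the same $W$. A type is
\emph{under $E$} if it is not a kind, or if its profile has a path to $E$ in $G_C$.

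When a substitution $[x\la N]$ is understood, we write $M^*$ for $\nf{M[x\la N]}$.

\begin{Prop}\label{visible}
Let $M$ and $N$ be normal and let $M[x\la N]$ be SN. Assume that (a) $M$ has a
proper type whose instance by $[x\la N]$ is an $E$-kind, or that (b) $M$ is a type
under $E$. Then
$$W(M^*)\subseteq(W(M)\setminus\{x\})\cup W(N),$$
and $W(N)$ can be omitted if $x\notin W(M)$.

\Proof By induction on the SN term $M[x\la N]$. Sorts are immediate, and the body
of an abstraction inherits (a).

Let $M$ be a product. If (a) holds, $M$ has a sort of $S_E$, so (b) holds too. If
$M^*$ is not a kind, there is nothing to prove. Otherwise $M$ is a kind, its domain
and codomain are under $E$, and the induction hypothesis applies to them.

Let $M$ be a neutral type under $E$ whose sort $s$ is not in $S_E$. If $W(M^*)$
were not empty, $M^*$ would be a kind, and a descent through kinds would reach in
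it a neutral type with sort in $S_E$. Then $M$ would be a kind, and $G_C$ would
have paths from $E$ to $\pr(M^*)$, to $\{s\}$ and back to $E$. This contradicts
$s\notin S_E$.

The remaining neutral terms satisfy (a). Variables are immediate. If
$M=M_1\cdot_{(y:A)B}M_2$, then $M_1$ satisfies (a). If $A^*$ is an $E$-kind, so is
$A$, and $M_2$ satisfies (a). It therefore suffices to show that
$W(M^*)\subseteq W(M_1^*)\cup W(M_2^*)$, the second set being needed only if $A^*$
is an $E$-kind. If $M_1^*$ is neutral, this holds by definition. If
$M_1^*=\lambda_{T'}y.P$, it is the induction hypothesis for the reduct
$P[y\la M_2^*]$, since $y\in W(P)$ only if $A^*$ is an $E$-kind.
\end{Prop}

\begin{Def} Level

\upshape Let $T$ be a normal tame type and let $n$ give labels to the variables.
The \emph{level} $\lev_n(T)$ is $-\infty$, an ordinal, or $\infty$, with
$\pm\infty+1=\pm\infty$. It is $-\infty$ if $T$ is not a kind. For kinds:
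\begin{itemize}
\item a sort has level $0$;
\item $\lev_n((x:A)B)=\max\big(\lev_n(A)+1,\ \sup_{k\in\mathbb N}\lev_{n[x:=k]}(B)\big)$;
\item a neutral type with an even or odd profile has level $\infty$;
\item a neutral type $T$ with profile in $E_j$ has level $\omega j$ if $E_j$ is
impredicative, and $\omega j+n(W_{E_j}(T))$ otherwise.
\end{itemize}
Here $n(W)$ is the sum of the labels of the variables of $W$. In $\Delta$ we use
the given labels and omit $n$.
\end{Def}

The level depends only on the class of $T$.

\begin{Prop}\label{bound}
Let $T$ be a normal tame kind with profile in $E_j$. If $E_j$ is impredicative,
then $\lev_n(T)\le\omega j$. Otherwise $\lev_n(T)\le\omega j+\#T+n(W_{E_j}(T))$.

\Proof By induction on $T$. Only a product $(x:A)B$ needs an argument. A domain or
codomain that is not a kind, or whose profile is in an earlier component,
contributes at most $\omega j$. If $E_j$ is impredicative it has no negative edge,
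so $A$ is of this form, and the bound follows.

Otherwise, suppose that $\pr(B)\in E_j$. Then $A$ is not an $E_j$-kind, since
$E_j$ is not impredicative. So $x\notin W_{E_j}(B)$, and the bound for $B$ does not
depend on the label of $x$. The increment on $\lev_n(A)$ is absorbed by $\#T$.
\end{Prop}

In particular, a type of level $\infty$ has an even or odd profile. By induction,
an ordinal level is at most $\omega(\ell+1)+\#T$, so it is less than $\omega^2$.

\begin{Prop}\label{dominate}
Let $(x:A)B$ be a normal tame kind in $\Delta$. Let $N:A$ be normal, with
$B[x\la N]$ SN. Then $\lev(B^*)\le\lev_{n[x:=k]}(B)$ for all large enough $k$.

\Proof Let $B_0$ be a type reached from $B$ by taking domains and codomains of
kinds. We show by induction on $B_0$ that $\lev_n(B_0^*)\le\lev_n(B_0)$ once $n(x)$
is large enough, uniformly in the labels of the variables bound on the way.

This is clear if $B_0^*$ is not a kind. Otherwise $B_0$ is a kind. Sorts and
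neutral types of level $\infty$ are immediate, and products follow from the
induction hypothesis.

Let $B_0$ be neutral with profile in $E_j$. Then $\pr(B_0^*)\in E_i$ for some
$i\le j$. If $i<j$, or if $E_j$ is impredicative, Proposition~\ref{bound} suffices.
Otherwise we use Proposition~\ref{visible}, with $W=W_{E_j}$. If $x\notin W(B_0)$,
then $x$ is not the head of $B_0$. So $B_0^*$ is neutral, has the same sort, and
$W(B_0^*)\subseteq W(B_0)$. If $x\in W(B_0)$, then
$$\lev_n(B_0^*)\le\omega j+\#B_0^*+n(W(B_0)\setminus\{x\})+n(W(N)).$$
This is at most $\lev_n(B_0)$ when $n(x)\ge\#B_0^*+n(W(N))$. The variables of $N$
belong to $\Delta$, so this threshold is uniform.
\end{Prop}

\subsection{Spaces}

Put $\kappa_k=\beth_{\omega^2+k}$ and $\kappa=\sup_k\kappa_k$. A cardinal $\mu$ is
identified with the set of smaller ordinals, and $2^\mu$ with the set of families
of bits indexed by $\mu$.

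\begin{Def} Space of a Type

\upshape Let $A$ be a class in $\Delta$. If $A$ is not a tame kind, $D(A)=\{0\}$.
If it is a tame kind of ordinal level $\alpha$, $D(A)=2^{\beth_\alpha}$. These
spaces are \emph{small}. If its level is $\infty$, then $D(A)=2^\kappa$ for an
even profile and $D(A)=\kappa$ for an odd profile.
\end{Def}

Each space has an element $0$. When a sort $s$ is a tame kind, we identify
$D(s)=2^{\aleph_0}$ with the set of all sets of marked terms, $0$ being the empty
set.

\begin{Def} Regular Pair

\upshape Let $T$ be the class of a tame kind $(x:A)B$ in $\Delta$, and let $\X$ be
a set of classes containing those of the variables of type $A$. The pair $(T,\X)$
is \emph{regular} if each class of $\X$ contains a normal $N:A$ such that
$B'[x\la N]$ is SN for some normal type $(x:A')B'$ in $T$.

A \emph{function} for this pair is a map $f$ on $\X\times D(A)$ with
$f(u,a)\in D(B[x\la u])$. The spaces $D(B[x\la u])$ are its \emph{fibres}.
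\end{Def}

\begin{Prop}\label{bij}
For each regular pair there is an injection $\Phi$ from $D(T)$ to the functions,
sending $0$ to the zero function, with the following properties.
\begin{enumerate}
\item If $D(T)$ is small, so are $D(A)$ and the fibres, and $\Phi$ is onto.
\item If $D(T)=2^\kappa$, then $D(A)$ is small or $\kappa$, and each fibre is small
or $2^\kappa$. A function is thus a family of bits indexed by triples $(u,a,i)$.
Let $O_k$ be the set of triples in which $a$ and $i$, when they range over
$\kappa$, are below $\kappa_k$. Then $\Phi$ is induced by a bijection $e$ from
$\kappa$ to the triples, with $e(\kappa_k)\subseteq O_k\subseteq e(\kappa_{k+3})$.
\item If $D(T)=\kappa$, then $D(A)$ is small or $2^\kappa$, and each fibre is small
or $\kappa$. Let $F_k$ be the set of functions that depend only on the bits of $a$
below $\kappa_k$, and whose values in fibres $\kappa$ are below $\kappa_k$. Then
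$\Phi(\kappa_k)\subseteq F_k\subseteq\Phi(\kappa_{k+3})$.
\end{enumerate}
Here $e(\kappa_k)$ and $\Phi(\kappa_k)$ denote images of sets of ordinals.

\Proof The set $\X$ contains fresh variables with every label. Together with
Proposition~\ref{dominate}, this gives
$$\lev(T)=\max\big(\lev(A)+1,\ \sup_{u\in\X}\lev(B[x\la u])\big).$$
Since $\X$ is countable, in case 1 there are exactly $\beth_{\lev(T)}$ triples
$(u,a,i)$ with $i$ the index of a bit in the fibre of $u$. A bijection of the index
sets gives $\Phi$.

In cases 2 and 3, the possible spaces are read from the signs of the edges to
$\pr(T)$. The fibres of fresh variables are not $\{0\}$, and either they or $D(A)$
are not small. Hence $O_k$ has cardinality $\kappa_k$, and $F_k$ has a cardinality
between $\kappa_k$ and $\kappa_k^{2^{\kappa_k}}=\kappa_{k+2}$. Well-order the union
of the $O_k$, or of the $F_k$, so that each of these sets is an initial segment,
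with the zero function first in case 3. The order type is $\kappa$, and the
enumeration has the stated bounds.
\end{Prop}

We fix such a $\Phi$ for each regular pair.

\subsection{Values}\label{values}

Only a variable of tame type $A$ may have a value, and this value is taken in
$D(A\rho)$. If a normal neutral term has a head with a value, then the marks of the
applications of this head are tame. So is the type of the term, when it is proper.

\begin{Def} Value and Validity

\upshape A normal neutral term with an inert head has value $0$ and is valid. For
any other normal term $M$ of tame type $U$, we define $\val(M,\rho)\in D(U\rho)$ by
recursion on $M$, simultaneously with Definition~\ref{interp}. If $D(U\rho)=\{0\}$,
the value is $0$ and $M$ is valid. Otherwise:
\begin{itemize}
\item A variable has the value given by $\rho$, and is valid.
\item A sort or a product has value $\I M\rho$, and is valid if it is valid as a
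type.
\item Let $M$ be an abstraction or an application with mark $T=(x:A)B$. Let $\X$ be
the set of classes of the elements of $\I A\rho$. We require $(T\rho,\X)$ to be
regular, and use its map $\Phi$.

If $M=\lambda_Tx.P$, its value is
$\Phi^{-1}\big((u,a)\mapsto\val(P,(\rho,u,a))\big)$. It is valid if $A$ is valid
and $P$ is valid under all these $(\rho,u,a)$.

If $M=M_1\cdot_TM_2$, we also require $M_2\rho\in\X$. Its value is
$\Phi(\val(M_1,\rho))(M_2\rho,\val(M_2,\rho))$. It is valid if $A$, $M_1$ and $M_2$
are.

If a requirement fails, the value is $0$ and $M$ is not valid.
\end{itemize}
\end{Def}

We must check that $\Phi^{-1}$ is applied inside the image of $\Phi$. This is done
in the next proof, by an induction that runs together with the definition.

Call two environments \emph{$(k,m)$-close} if they differ only in their values in
$2^\kappa$, these values agree on the bits below $\kappa_m$, and all values in
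$\kappa$ are below $\kappa_k$. Closeness is preserved when $k$ increases or $m$
decreases. Every environment is close to itself for some $k$.

\begin{Prop}\label{close}
For each normal $M$ and each $k$ there is $m\ge k$ with the following property.
Under two $(k,m)$-close environments, the interpretations of $M$ are equal, if $M$
is a type. Its values are equal if their space is small, are equal and below
$\kappa_m$ if it is $\kappa$, and agree below $\kappa_k$ if it is $2^\kappa$.

\Proof By induction on $M$. We take for $m$ the maximum of the finitely many numbers
needed in the cases below, so it does not depend on the substitution. Sorts,
variables and values $0$ are immediate. The interpretation of a neutral type is
determined by a small value.

In an active product $(x:A)B$, if $x$ has a value and $A\rho$ is a kind, then
$\pr(A\rho)$ has an even path to a quantifier vertex. So $D(A\rho)\neq\kappa$.
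Extending close environments in the same way therefore keeps them close, and the
induction hypothesis applies.

For an abstraction or an application, the induction hypothesis for $A$ gives the
same $\X$, the same requirements and the same $\Phi$ on both sides. The case where
$D(T\rho)$ is small is then immediate.

Let $M=\lambda_Tx.P$ and let $m_0$ be given by $(P,k)$. If $D(T\rho)=\kappa$, two
arguments that agree below $\kappa_{m_0}$ give $(k,m_0)$-close extensions. So the
two functions are equal and lie in $F_{m_0}$. They are in the image of $\Phi$, with
an index below $\kappa_{m_0+3}$. If $D(T\rho)=2^\kappa$, a bit below $\kappa_k$
corresponds to some $(u,a,i)\in O_k$. The extensions by $(u,a)$ are
$(k,m_0)$-close, so the values of $P$ agree at $i$.

Let $M=M_1\cdot_TM_2$. If $D(T\rho)=\kappa$, let $m_1$ be given by $(M_1,k)$. The
two functions are equal and lie in $F_{m_1}$, and we conclude with the induction
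hypothesis for $(M_2,m_1)$. If $D(T\rho)=2^\kappa$, let $m_2$ be given by $(M_2,k)$.
The two arguments are equal and the required bits have indices in $O_{m_2}$. We
conclude with the induction hypothesis for $(M_1,m_2+3)$.
\end{Prop}

Interpretations, values and validity do not change when the context and the
environment are extended.

\begin{Prop}\label{coherent}
Convertible normal types that are valid under $\rho$ have the same interpretation.
Convertible normal terms of the same tame type that are valid under $\rho$ have the
same value.

\Proof By induction by comparison. Inactive types, spaces $\{0\}$, and pairs of
neutral terms with an inert head are immediate. If the constructors agree, apply the
induction hypothesis to the subterms used in the definition. In particular, the
domains of the marks have the same interpretation, so both sides use the same $\Phi$.

It remains to compare $\lambda_Ty.P$ with a neutral term $M$. Let $\Phi$ be the map
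used for the abstraction. Under each $(\rho,u,a)$ used there, the term $M\cdot_Ty$
is valid and has value $\Phi(\val(M,\rho))(u,a)$. This holds also for an inert head,
because $\Phi(0)=0$. By the induction hypothesis it is the value of $P$. So the value
of the abstraction is $\Phi^{-1}(\Phi(\val(M,\rho)))=\val(M,\rho)$.
\end{Prop}

\begin{Prop}\label{subst}
Let $N$ be a normal term of tame type $A_0$ in $\Gamma$. Let $\rho$ be an environment
for $\Gamma\,\Gamma'[x\la N]$ under which $N$ is valid. Let $\rho'$ be an environment
for $\Gamma[x:A_0]\Gamma'$ that agrees with $\rho$ and gives $x$ the class $N\rho$
and the value $\val(N,\rho)$.

Let $M$ be normal and valid under $\rho'$, with $M[x\la N]$ SN. If $M$ is a low type,
then $M^*$ is valid under $\rho$ and $\I{M^*}\rho=\I M\rho'$. If $M$ has a tame type
whose instance by $[x\la N]$ is proper, then $M^*$ is valid under $\rho$ and
$\val(M^*,\rho)=\val(M,\rho')$.

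\Proof By induction on the SN term $M[x\la N]$.

For types, we have $M\rho'\equiv M^*\rho$ and both types are low, so both are active
or neither is. Inactive types and sorts are immediate. Products follow from the
induction hypothesis; if the bound variable has a value on one side only, both
codomains are inactive. An inert head gives the least candidate on both sides. For
another neutral type we use the statement on values, proved below for neutral terms.
If $M^*$ is then a sort or a product, its value is already the candidate
$\I{M^*}\rho$.

For values, the space is the same on both sides. The space $\{0\}$, inert heads and
variables are immediate. Sorts and products have been treated as types. For an
abstraction, the induction hypothesis for the domain of the mark gives the same
regular pair, and that for the body gives the same function.

Let $M=M_1\cdot_TM_2$ with $T=(y:A)B$. The induction hypothesis applies to $A$, $M_1$
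and $M_2$. If $M_1^*$ is neutral, then $M^*=M_1^*\cdot_{T^*}M_2^*$. When its head has
a value, the two sides are computed in the same way. When its head is inert, $M_1$ has
value $0$, and both sides are $0$.

Otherwise $M_1^*=\lambda_{T'}y.P$ with $T'=(y:A')B'$, and this abstraction is valid.
By Proposition~\ref{coherent}, $\I{A'}\rho=\I{A^*}\rho=\I A\rho'$. So the abstraction
and the application use the same $\Phi$, and
$$\val(M,\rho')=\val\big(P,(\rho,M_2^*\rho,\val(M_2^*,\rho))\big).$$
The term $P$ is valid under this environment. We conclude with the induction
hypothesis for $P[y\la M_2^*]$, which is a strict reduct of $M[x\la N]$ and has normal
form $M^*$.
\end{Prop}

\subsection{Reducibility}

Now $C$ may be rich or not. In both cases, convertible valid normal types have the
same interpretation. We call this property \emph{coherence}.

\begin{Def} Reducible Substitution

\upshape Let $\sigma$ be a well-typed substitution that represents the classes of an
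environment $\rho$. It is \emph{reducible} if each variable $x$ has a normal type $A$,
valid under $\rho$, such that $x\sigma\in\I A\rho$, and $x\sigma$ is a variable when
$A$ is not low.
\end{Def}

\begin{Lem}\label{fund}
Let $M$ be SN and let $\sigma$ be reducible for $\rho$. Then
\begin{enumerate}
\item $M\sigma$ is SN;
\item $M\sigma\in\I U\rho$ for every normal type $U$ of $M$ that is valid under $\rho$;
\item if $M$ is normal, it is valid under $\rho$: as a type if it has a sort, and as a
term whenever its value is defined.
\end{enumerate}

\Proof By induction on the SN term $M$, for all contexts and all $\sigma,\rho$. Sorts
are immediate, and variables follow from coherence.

We first make a remark about a binder $x:A$ in $M$ or in its mark. By the induction
hypothesis, $A\sigma$ is SN and $\nf A$ is valid. So $\sigma$ remains reducible when
it is extended by a variable of $\Delta$ of type $A\sigma$. If $A$ is low, it also
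remains reducible when extended by any $u\in\I{\nf A}\rho$. The first extension proves
1 for products and abstractions.

\emph{Products.} The type $U$ is a sort, so 2 follows from 1. If $M$ is normal and
active, its domain is low, and the second extension proves its validity.

\emph{Abstractions.} Let $M=\lambda_Tx.P$ and $\nf T=(x:A)B$. The type $\nf T$ is
valid, so by coherence we may take $U=\nf T$. If it is not active, 2 follows from 1.
Otherwise take $u$, $\rho'$ and $T'$ as in Definition~\ref{interp}. By the induction
hypothesis, $B$ is valid under $\rho'$ and $P(\sigma,u)\in\I B\rho'$. This term is the
head reduct of $M\sigma\cdot_{T'}u$, which is therefore SN and belongs to
$\I B\rho'$.

\emph{Applications with a head redex.} Apply the induction hypothesis to the head
reduct, and to the argument and marks of the redex. Then use closure under head
expansion.

\emph{Neutral applications.} Let $M=M_1\cdot_TM_2$ and $\nf T=(x:A)B$. The terms
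$M_1\sigma$, $M_2\sigma$ and $T\sigma$ are SN, and $\nf T$ and $A$ are valid. There
are three cases.
\begin{itemize}
\item $T$ is not low. Then the type of the head of $M$ is not low either. So $M\sigma$
is neutral and SN, and belongs to every candidate of its type.

\item $\nf T$ is low and not active. Then $\pr(T\sigma)$ lies in an earlier component
$C'$, and $(H_{C'})$ shows that $M\sigma$ is SN. The class $U\rho$ is an instance of
the codomain of $T\sigma$, so $U$ is not active, and 2 follows.

\item $\nf T$ is active. Then $M_1\sigma\in\I{\nf T}\rho$ and $M_2\sigma\in\I A\rho$.
So $M\sigma\in\I B\rho'$ for every extension $\rho'$ by $M_2\sigma$ allowed in
Definition~\ref{interp}, which proves 1. If $\pr(B)\notin C$, then $U$ is not active
and 2 follows. If $\pr(B)\in C$ and $C$ is not rich, 2 follows from
Proposition~\ref{poorinst}.

Otherwise $A$ is tame, and $N=\nf{M_2}$ is valid by the induction hypothesis. Take
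$\rho'=(\rho,M_2\sigma,\val(N,\rho))$. By the induction hypothesis for $B$, this type
is valid under $\rho'$ and $B[x\la M_2]\sigma$ is SN. So $B[x\la M_2]$ is SN, and so
is its reduct $B[x\la N]$. Proposition~\ref{subst} and coherence give
$\I B\rho'=\I U\rho$.
\end{itemize}

It remains to prove 3 for a normal abstraction or application with mark $T=(x:A)B$,
when $C$ is rich. We may assume that the space of $M$ is not $\{0\}$ and that $M$ has
no inert head. Then $T$ is a tame kind. So is $T\rho$, which is proper because
$T\sigma$ is SN. For each $u\in\I A\rho$, the induction hypothesis shows that
$B(\sigma,u)$ is SN, hence so is $(\nf{B\sigma})[x\la\nf u]$. Thus $(T\rho,\X)$ is
regular. For an application we also have $M_2\sigma\in\I A\rho$. The validity of the
subterms follows from the induction hypothesis.
\end{Lem}

\begin{Lem}\label{markedSN}
Every marked term that is well-typed in a proper context is SN.

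\Proof We first prove $(H_C)$. Consider the identity substitution on a finite initial
part of $\Delta$, with all variables inert. By induction on the length of this part and
Lemma~\ref{fund}(3), it is reducible. Let $M$, $N$, $T$ be as in $(H_C)$, with
$\nf T=(x:A)B$. This type is active. Lemma~\ref{fund} gives $M\in\I{\nf T}\rho$ and
$N\in\I A\rho$, so $M\cdot_TN$ is SN.

Thus $(H_C)$ holds for every component, and the lemma follows by induction on the
structure of the term. A product or an abstraction is SN when its subterms are. Its
domain is treated first, so that the extended context is proper. An application is
handled by $(H_C)$ for the component of its mark.
\end{Lem}

\begin{Theo}\label{norm} Normalization

For every pure type system $\T$, the following are equivalent.
\begin{enumerate}
\item $\T$ is not paradoxical.
\item Every well-typed term of $\T_{\beta\eta}$ is strongly $\beta\eta$-normalizing.
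\item Every well-typed term of $\T_{\beta\eta}$ has a $\beta\eta$-normal form.
\item Every well-typed term of $\T_\beta$ has a $\beta$-normal form.
\end{enumerate}
For finite systems these conditions are decidable.

\Proof Clearly 2 implies 3 and 4. Each of these implies 1, by Lemma~\ref{paradox}.

Assume 1. A derivation uses finitely many sorts, so we may assume that $\T$ is finite.
A \emph{marking} of $t$ is a marked term that gives back $t$ when we delete the marks
of applications and keep only the domains of the marks of abstractions. All markings
of $t$ are convertible.

By induction on a derivation of $\Gamma\vdash t:A$ in $\T_{\beta\eta}$, the term $t$
has a marking of the corresponding type, and $A$ is a sort or has a marking that is a
type. The declarations of $\Gamma$ also have markings that are types. For an
abstraction, the mark comes from the first premise. For an application, it is the
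marking of the type of the function, and substitution gives a marking of the result
type. The other rules are immediate.

By Lemma~\ref{markedSN} and induction on its length, the marked context is proper. So
the marking of $t$ is SN. Each $\beta$-step lifts to a step on markings, so $t$ is
strongly $\beta$-normalizing.

Finally, an $\eta$-step followed by a $\beta$-step can be replaced by a $\beta$-step
followed by $\beta\eta$-steps. If the $\beta$-redex was already present, contract it
first. If the $\eta$-step created it, the $\eta$-redex was itself applied to an
argument, and a $\beta$-step has the same effect. Since $\eta$-steps decrease the size,
an infinite $\beta\eta$-reduction from $t$ would give one that begins with a
$\beta$-step. Repeating this would give an infinite $\beta$-reduction.
\end{Theo}

The implication from 4 to 2 contains Geuvers' conjecture. The implication from 3 to 2
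is the Barendregt--Geuvers--Klop conjecture for $\beta\eta$. By Section 2.3, the
normalization of $Meta$ assumed in \cite{Dowek} is a special case.

\section{A Complete Method}

From now on $\T$ is finite and not paradoxical, and typing refers to $\T_{\beta\eta}$.
We search for pure terms and restore the domains of abstractions afterwards. In a
non-functional system a product may have several derivations, so we search for a type
together with its exact profile.

\begin{Def} Long Terms

\upshape We define three judgements in a context $\Theta$, which is shown only when it
changes. The judgement $u\Leftarrow A$ says that $u$ is a long term of type $A$. The
judgement $u::p$ says that $u$ is a long type of profile $p$, where $p$ is a non-empty
set of sorts. The judgement $B\rhd\vec u\rhd A$ says that the list of arguments
$\vec u$ leads from $B$ to $A$.
$$\frac{\Theta[y:A_1]\vdash u\Leftarrow A_2}{\lambda y.u\Leftarrow(y:A_1)A_2}\qquad
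\frac{u::p}{u\Leftarrow s}\ (s\in p)\qquad
\frac{B\rhd\vec u\rhd A}{(w~\vec u)\Leftarrow A}\ (w:B\in\Theta,\ A\text{ neutral})$$
$$\frac{}{s::Ax(s)}\qquad
\frac{u::p\quad\Theta[y:u]\vdash v::q}{(y:u)v::R(p,q)}\qquad
\frac{B\rhd\vec u\rhd s}{(w~\vec u)::\{s\}}\ (w:B\in\Theta)$$
$$\frac{u\Leftarrow B_1\quad B_2[y\la u]\rhd\vec u\rhd A}
{(y:B_1)B_2\rhd u,\vec u\rhd A}\qquad
\frac{B\equiv A}{B\rhd[~]\rhd A}\ (B\text{ a sort or neutral})$$
The \emph{subject} of a judgement is its term $u$ or its list $\vec u$. The context and
the types $A$ and $B$ are its \emph{data}, and are taken up to $\equiv$.
\end{Def}

\begin{Def} State

\upshape A \emph{goal} is a judgement whose subject is an existential variable. Let
$\vec x$ be the variables added to the initial context. An unknown term is written
$h(\vec x)$, and the application of $z$ to an unknown list is written $k(\vec x,z)$. A
\emph{constraint} is an equation $B\equiv A$. A \emph{state} is a term together with a
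list of goals and constraints. The initial state for a type $P$ in a context $\Gamma$
has the term $h()$ and the single goal $\Gamma\vdash h()\Leftarrow P$.

Data may be $\beta\eta$-reduced, existential variables being treated as inert symbols.
A goal $h::p$ is always \emph{ready}. A goal $h\Leftarrow A$ or $B\rhd k\rhd A$ is ready
when $A$, respectively $B$, has been reduced to a product, a sort, or a term headed by
a variable of its context. A constraint is ready when both sides have been reduced to
normal forms without existential variables.
\end{Def}

\begin{Def} Search Tree

\upshape A state with an empty list is a \emph{success leaf}. In any other state we
select a ready item, by any terminating procedure.

If it is a constraint with identical sides, the state has one son, obtained by deleting
it. If the sides differ, the state has no son.

If it is a goal, there is one son for each rule that fits it and each choice of the head
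$w$, the sort and the profiles in this rule. The goal is replaced by the premises, in
their order, with new existential variables as subjects. The subject of the conclusion
is substituted for the old variable throughout the state. Thus the choice of a head gives
$h(\vec x)\la k(\vec x,w)$, and the last two rules give
$$k(\vec x,z)\la k'(\vec x,(z~h(\vec x)))\qquad\text{and}\qquad k(\vec x,z)\la z.$$
\end{Def}

A state may also be discarded as soon as one of its constraints is seen to have no true
instance, for example by a clash of rigid heads.

Consider the example that needs splitting in \cite[Section 5.2]{Dowek}. The hypotheses
are $u:(P:Prop)((I~P)\ra P)$, $v:(I~(A\ra B))$ and $w:A$, and the goal is $B$. The head
$u$ leads to the goals $h_1\Leftarrow Prop$, $h_2\Leftarrow(I~h_1)$ and
$h_1\rhd k\rhd B$, the last of which is not ready. The choice $h_2\la v$ gives the
constraint $(I~(A\ra B))\equiv(I~h_1)$, which forces $h_1$ to become $A\ra B$. The last
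goal is then ready and asks for one more argument. We obtain $(u~(A\ra B)~v~w)$ without
guessing the number of arguments.

\section{Properties}

\subsection{Well-typedness}

The data of a judgement are \emph{legal} if, up to $\equiv$, its context is well-formed,
$B$ is a type, and $A$ is a type or a sort.

\begin{Prop}\label{legal}
Consider a derivable judgement with legal data. If it is $u\Leftarrow A$, then $u$ is the
erasure of a term of type $A$. If it is $u::p$, then $u$ is the erasure of a $p$-type. If
it is $B\rhd\vec u\rhd A$, then $\vec u$ is the erasure of a list $\vec t$ such that $e:B$
implies $(e~\vec t\,):A$.

Moreover, in a rule whose conclusion has legal data, a premise has legal data as soon as
the premises on its left are derivable.

\Proof By induction on derivations, reading the premises from left to right. By
Theorem~\ref{norm}, a type convertible to a product has a $\beta$-normal form
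$(y:A_1)A_2$, which is a type by subject reduction. So $A_1$ and $A_2$ are types.

In the first rule we use $A_1$ as the domain of the abstraction. In the rule for an
argument, the first premise gives a term $t$ of type $B_1$, and $B_2[y\la t]$ is a type.
In the rule for a product, the first premise gives a $p$-type, so the extended context is
well-formed, and the product has all the sorts of $R(p,q)$. The other rules follow by
conversion. In the last one, if $A$ is a sort, it is the normal form of $B$ and is
therefore a type.
\end{Prop}

\begin{Prop}\label{progress}
In every state of the tree that is not a success leaf, leftmost reduction makes the first
item ready.

\Proof A state describes an unfinished derivation whose open premises are its items, in
order. By induction on the branch, the existential variables in the data of an item are
subjects of goals on its left. So the first item has none. All the premises on the left of
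the path from the root to this item are finished. By Proposition~\ref{legal}, the data
along this path are legal. By Theorem~\ref{norm}, the types in the first item have normal
forms, and each is a product, a sort or a neutral term.
\end{Prop}

So a terminating selection procedure exists, and the tree is computable. It is finitely
branching because $S$ and the contexts are finite.

\subsection{Soundness}

\begin{Theo}\label{sound} Soundness

Let $P$ be a type in $\Gamma$. From the term $u$ of a success leaf one can compute a term
$t$ such that $|t|=u$ and $\Gamma\vdash t:P$ in $\T_{\beta\eta}$.

\Proof The conversions found along the branch remain true when existential variables are
instantiated. So the branch gives a derivation of $\Gamma\vdash u\Leftarrow P$. We apply
Proposition~\ref{legal}, whose construction only requires normalizing types.
\end{Theo}

\subsection{Completeness}

\begin{Prop}\label{long}
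If $\Theta\vdash t:A$, there is exactly one $u\equiv t$ such that
$\Theta\vdash u\Leftarrow A$, and this judgement has exactly one derivation.

\Proof We start with a neutral term $(w~t_1\dots t_m)$ whose arguments have long forms
$u_1,\dots,u_m$. Let $(y_1:U_1)\dots(y_n:U_n)U_0$ be the $\beta$-normal form of its type,
with $U_0$ not a product. If the variables $y_i$ have long forms $y_i'$, the rules show
that
$$\lambda y_1\dots\lambda y_n.(w~u_1\dots u_m~y_1'\dots y_n')$$
is a long form of the term. Taking $m=0$, an induction on the normal type shows that every
variable has a long form.

By Theorem~\ref{norm} we may assume that $t$ is $\beta$-normal, and we use induction on $t$
and generation. Neutral terms have just been treated. Sorts and abstractions are immediate.
If $t$ is a product formed by the rule $\tr{s,s',s''}$, the induction hypothesis gives
$u::p$ and $v::q$ with $s\in p$ and $s'\in q$. Then $s''\in R(p,q)$, as required.

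For uniqueness, compare by induction two derivations with convertible data and subjects.
For $\Leftarrow$ and $\rhd$, the data determine the rule. For $::$, the subject is a sort,
a product or a neutral term, and this determines the rule. Heads coincide, and the subjects
of the premises are convertible. By the induction hypothesis, these subjects and their
profiles are equal, and hence so are those of the conclusions.
\end{Prop}

\begin{Theo}\label{complete} Completeness

Let $\T$ be a finite pure type system in which every well-typed term of $\T_\beta$ has a
$\beta$-normal form. Let $P$ be a type in a context $\Gamma$ of $\T_{\beta\eta}$. For any
selection procedure, the search tree is computable and finitely branching, and its success
leaves are in bijection with the $\beta\eta$-classes of proofs of $P$ in $\Gamma$.

If the hypothesis on $\T$ fails, some type has a proof that is not convertible to any
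normal term.

\Proof By Theorem~\ref{norm}, the hypothesis says that $\T$ is not paradoxical. The last
claim is then Lemma~\ref{paradox}.

Let $\Gamma\vdash t:P$ and consider the derivation given by Proposition~\ref{long}. Suppose
that it extends the unfinished derivation of a state, as it does at the root. If the
selected item is a constraint, this constraint holds and is deleted. If it is a goal, the
form that makes it ready persists in every instance. So the rule and the choices made at
this place by the derivation define exactly one son, which the derivation again extends.

Each step uses one rule or one equation of the derivation, so we reach a success leaf.
Distinct success leaves give distinct derivations. By Proposition~\ref{long}, their terms
are not convertible. By Theorem~\ref{sound}, each of them denotes a proof.
\end{Theo}

For an infinite system with the same hypothesis, every proof belongs to a finite subsystem,
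which is not paradoxical. If the axioms and rules are recursively enumerable, we interleave
the searches in an increasing sequence of finite subsystems that exhausts $\T$, starting
from one in which $P$ is a type in $\Gamma$. This finds every proof up to conversion.
Repetitions can be removed by comparing normal forms.

\section*{Conclusion}

The pure type systems with $\eta$-conversion in which every proof can be found by
enumerating normal terms are exactly those that are not paradoxical. For a finite system
this can be checked on the axioms and rules. No functionality assumption, auxiliary type
system or normalization conjecture is needed.

We have not studied the efficiency of the method. Nor have we treated unification with
unfilled existential variables, which is discussed at the end of \cite{Dowek}.

\begin{thebibliography}{99}

\bibitem{Bar84} H. Barendregt, \emph{The Lambda Calculus: Its Syntax and Semantics},
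North-Holland, 1984.

\bibitem{Bar92} H. Barendregt, Lambda calculi with types, \emph{Handbook of Logic in
Computer Science}, vol. 2, Oxford University Press, 1992, pp. 117--309.

\bibitem{Barthe} G. Barthe, Existence and uniqueness of normal forms in pure type systems
with $\beta\eta$-conversion, \emph{Computer Science Logic}, LNCS 1584, 1999, pp. 241--259.

\bibitem{BHS} G. Barthe, J. Hatcliff, M. H. S{\o}rensen, Weak normalization implies strong
normalization in a class of non-dependent pure type systems, \emph{Theoretical Computer
Science} 269, 2001.

\bibitem{Dowek} G. Dowek, A complete proof synthesis method for the cube of type systems,
\emph{Journal of Logic and Computation} 3(3), 1993; arXiv:2306.05835.

\bibitem{DHW} G. Dowek, G. Huet, B. Werner, On the definition of the eta-long normal form in
type systems of the cube, arXiv:2307.00854.

\bibitem{Geuvers92} H. Geuvers, The Church--Rosser property for $\beta\eta$-reduction in
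typed $\lambda$-calculi, \emph{Logic in Computer Science}, 1992, pp. 453--460.

\bibitem{Geuvers93} H. Geuvers, \emph{Logics and Type Systems}, PhD thesis, Nijmegen, 1993.

\bibitem{Girard} J.-Y. Girard, \emph{Interpr\'etation fonctionnelle et \'elimination des
coupures de l'arithm\'etique d'ordre sup\'erieur}, thesis, Universit\'e Paris VII, 1972.

\bibitem{Hurkens} A. Hurkens, A simplification of Girard's paradox, \emph{Typed Lambda
Calculi and Applications}, LNCS 902, 1995.

\bibitem{LDM} S. Lengrand, R. Dyckhoff, J. McKinna, A focused sequent calculus framework for
proof-search in pure type systems, \emph{Logical Methods in Computer Science} 7(1:6), 2011.

\bibitem{MW} P.-A. Melli\`es, B. Werner, A generic normalisation proof for pure type systems,
\emph{Types for Proofs and Programs}, LNCS 1512, 1998.

\bibitem{Munoz} C. Mu\~noz, Proof-term synthesis on dependent-type systems via explicit
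substitutions, \emph{Theoretical Computer Science} 266, 2001.

\bibitem{NA25} C. Norman, J. Avigad, Canonical for automated theorem proving in Lean,
\emph{Interactive Theorem Proving}, 2025; arXiv:2504.06239.

\bibitem{NA26} C. Norman, J. Avigad, Implementing dependent type theory inhabitation and
unification, arXiv:2603.01463, 2026.

\bibitem{OpenAI} OpenAI, Weak and strong normalization in pure type systems, preprint,
25 September 2026, \texttt{github.com/openai/math}.

\bibitem{SK} P. Sokolov, A. Kuklev, A sound pure type system with ranks as sorts and
Type-in-Type, arXiv:2610.25085, 2026.

\end{thebibliography}

\end{document}
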